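\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\def\dR{{\mathbb R}}
\def\dC{{\mathbb C}}
\def\cH{{\mathcal H}}
\def\cI{{\mathcal I}}
\def\dom{{\rm dom\,}}
\def\ran{{\rm ran\,}}
\def\rank{{\rm rank\,}}
\def\supp{{\rm supp\,}}
\def\dist{{\rm dist}}
\def\uphar{{\upharpoonright\,}}
\def\one{{\mathbf 1}}
\def\f{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Compressions, extensions and finite rank perturbations]
{Compressions, extensions and finite rank perturbations of selfadjoint operators: a complete set of invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Selfadjoint operators in a separable Hilbert space are classified up to unitary equivalence modulo operators of finite rank. We also determine when two selfadjoint operators have a common compression of finite codimension, and when they are extensions of one symmetric operator, densely defined or not, with finite deficiency indices. No restriction is imposed on spectral type or multiplicity. The main step is an absorption theorem for singular spectrum, with an absolute bound on the rank.
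\end{abstract}
\maketitle

\section{Introduction}
\textit{Notations.}
Hilbert spaces are complex and separable, and subspaces are closed. For a selfadjoint operator $A$ we write $E_A$ for its spectral measure and $\sigma_e(A)\subseteq\dR$ for its essential spectrum. Unitary equivalence is denoted by $\cong$. Multiplication by the variable in $L^2(\dR,\mu)$ is denoted by $M_\mu$. If $D$ is an at most countable family of real numbers, then $[D]$ is the diagonal operator with these entries. A \textit{singular} measure is one that is singular with respect to Lebesgue measure; it may have atoms. The \textit{gaps} of a closed set $K\subseteq\dR$ are the components of $\dR\setminus K$.
\vskip 0.3cm

The compression of a selfadjoint operator $A$ in $\cH$ to a subspace $\cH_0$ is the operator $P_{\cH_0}A\uphar(\dom A\cap\cH_0)$, where $P_{\cH_0}$ is the orthogonal projection. Stenger \cite{St} proved that it is selfadjoint when $\cH_0$ has finite codimension. Nudelman \cite{Nud} extended this to maximal dissipative operators, and compressions of exit space extensions were described in \cite{DL,Mog}.

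In infinite codimension very little is preserved. Let $S$ be a closed symmetric operator whose domain is dense in such a subspace $\cH_0$, with $P_{\cH_0}S$ closed. Arlinski\u{\i} \cite{Arl} showed that every closed symmetric extension of $P_{\cH_0}S$ in $\cH_0$ is the compression of a selfadjoint extension of $S$; see also \cite{CD}. This leaves the question of what exactly a compression of \textit{finite} codimension preserves. It belongs to a group of three classification problems. Given selfadjoint operators $A$ and $B$, when is it true, up to unitary equivalence, that
\begin{enumerate}
\item[(a)] $A$ and $B$ extend one symmetric operator with finite deficiency indices;
\item[(b)] $A$ and $B$ have a common compression of finite codimension;
\item[(c)] $A$ and $B$ differ by a bounded operator of finite rank?
\end{enumerate}

For matrices, compressions and perturbations of given rank are characterized by interlacing inequalities \cite{FP,Th}. For bounded operators, problem (c) has been solved with larger ideals in place of the finite rank operators. The Weyl--von Neumann theorem deals with compact perturbations, and Kuroda refined it to the other normed ideals that are larger than the trace class. For the trace class, the absolutely continuous part is an invariant by the Kato--Rosenblum theorem; see \cite[Chapter X]{Ka} for these results. The complete classification modulo the trace class is due to Carey and Pincus \cite{CP}.

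For rank one, Aronszajn and Donoghue \cite{Ar,Do} found necessary conditions. Poltoratski \cite{Po} studied their converse for cyclic operators. He proved, in particular, that two mutually singular, singular measures with full support are the spectral types of a rank one pair, and he showed that interlacing alone is not sufficient in general. We know of no earlier criterion for (a), (b) or (c) that applies to arbitrary selfadjoint operators.

The purpose of this paper is to solve all three problems. Let $\rho$ be a finite measure that dominates $E_A$ and $E_B$, and let $m_A,m_B$ be the spectral multiplicity functions, defined $\rho$-a.e.\ with values in $\{0,1,\dots,\infty\}$. Suppose that $\sigma_e(A)=\sigma_e(B)=K$. A \textit{shift function} of the pair $(A,B)$ is an integer-valued step function $\xi$ on $\dR\setminus K$ such that
\[
\xi(t+0)-\xi(t-0)=\dim\ker(A-t)-\dim\ker(B-t),\qquad t\in\dR\setminus K.
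\]
It is determined by the discrete eigenvalues, up to an additive integer on each gap. Consider the following conditions:
\begin{enumerate}
\item[(I)] the absolutely continuous parts of $A$ and $B$ are unitarily equivalent;
\item[(II$_n$)] $m_A\le m_B+n$ and $m_B\le m_A+n$ hold $\rho$-a.e.;
\item[(III$_n$)] $\sigma_e(A)=\sigma_e(B)=K$, and there is a shift function with $|\xi|\le n$.
\end{enumerate}
For operators in infinite-dimensional spaces we prove the following.
\begin{itemize}
\item \textit{Property {\rm(a)} holds if and only if {\rm(I)}, {\rm(II$_n$)} and {\rm(III$_n$)} hold for some $n$. The least possible deficiency index is comparable to the least such $n$, with absolute constants} (Theorem \ref{ext}).
\item \textit{Property {\rm(b)} holds if and only if, in addition, the bounded shift function can be chosen so that, for some integer $k$,}
\begin{equation}\label{logint}
\int_{\dR\setminus K}\frac{|\xi(t)-k\one_{(0,\infty)}(t)|}{1+|t|}\,dt<\infty
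\end{equation}
(Theorem \ref{comp}).
\item \textit{Property {\rm(c)} holds if and only if the conditions for {\rm(a)} hold with an integrable shift function} (Theorem \ref{rank}).
\end{itemize}
For bounded operators the three properties coincide. In all three problems, the singular spectrum lying on $K$ matters only through its multiplicity, and only up to a bounded error.

Necessity follows from classical facts. Sufficiency rests on Theorem \ref{absorb}: \textit{if $\sigma$ is a singular measure carried by $\sigma_e(A)$, then $A\oplus M_\sigma$ is unitarily equivalent to a perturbation of $A$ whose rank is bounded by an absolute constant.}

The reduction of a classification to an absorption statement follows the Weyl--von Neumann pattern. We use the exponential representation of Nevanlinna functions \cite{AD} and the Simon--Wolff theorem \cite{SW}. Building rank one pairs by successive small changes of the spectral shift function is a method taken from \cite{Po}. The obstacle here is that the gaps of $K$ force changes which are not small, and infinitely many of them may create unwanted singular spectrum. We prevent this by distributing the changes, in alternating blocks, among a fixed number of rank one perturbations (Proposition \ref{point}).

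\section{Perturbations of rank one and compressions of codimension one}
\subsection{Nevanlinna functions}
Let $F\not\equiv0$ be a Nevanlinna function, that is, a function holomorphic in $\dC_+$ with nonnegative imaginary part. Denote by $\mu_F$ and $\nu_F$ the measures in the integral representations of $F$ and $-1/F$, and put $\eta_F(t)=\pi^{-1}\arg F(t+i0)\in[0,1]$. The following facts are classical \cite{AD,Do}.
\begin{enumerate}
\item[(N1)] With a real constant $C$,
\[
\log F(z)=C+\int\Big(\frac1{t-z}-\frac t{1+t^2}\Big)\eta_F(t)\,dt .
\]
Every measurable function with values in $[0,1]$ occurs as $\eta_F$.
\item[(N2)] The absolutely continuous parts of $\mu_F$ and $\nu_F$ are both equivalent to Lebesgue measure on $\{0<\eta_F<1\}$. Their singular parts are mutually singular, and $F(x+i0)=0$ at each atom $x$ of $\nu_F$.
\item[(N3)] The supports of $\mu_F$ and $\nu_F$ have the same limit points. An open interval contains none of these points if and only if $\eta_F$ is there a $\{0,1\}$-valued step function with locally finitely many jumps. In that case $\eta_F$ rises exactly at the atoms of $\mu_F$ and falls exactly at the atoms of $\nu_F$.
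\end{enumerate}

\begin{proposition}\label{one}
Let $A$ be selfadjoint, let $\f\ne0$, and put $R_z=(A-z)^{-1}$. Consider the two cases
\begin{enumerate}
\item $B=A+(\cdot,\f)\f$ and $F(z)=1+(R_z\f,\f)$;
\item $\|\f\|=1$, $B$ is the compression of $A$ to $\f^\perp$, and $F(z)=(R_z\f,\f)$.
\end{enumerate}
In both cases $A\cong A_0\oplus M_{\mu_F}$ and $B\cong A_0\oplus M_{\nu_F}$ for some $A_0$. Consequently {\rm(I)}, {\rm(II$_1$)} and {\rm(III$_1$)} hold, and $\eta_F$ is a shift function.

In case {\rm(1)},
\begin{equation}\label{mass}
F(z)=\exp\int\frac{\eta_F(t)\,dt}{t-z},\qquad \mu_F(\dR)=\nu_F(\dR)=\int\eta_F\,dt<\infty ,
\end{equation}
and every nonzero integrable function with values in $[0,1]$ occurs as $\eta_F$.

In case {\rm(2)},
\begin{equation}\label{logone}
\int\frac{|\eta_F(t)-\one_{(0,\infty)}(t)|}{1+|t|}\,dt<\infty ,
\end{equation}
and every Nevanlinna function with $-iyF(iy)\to1$ as $y\to\infty$ occurs as $F$.
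\end{proposition}
\begin{proof}
Let $A_0$ be the part of $A$ in the orthogonal complement of the cyclic subspace generated by $\f$. Case (1) is the standard theory of rank one perturbations; see \cite[Chapter 11]{Si}.

In case (2) one checks directly that
\[
\widetilde R_z:=(B-z)^{-1}P_{\f^\perp}=R_z-F(z)^{-1}(R_z\,\cdot,\f)R_z\f .
\]
For $\psi=R_i\f$ the resolvent identity gives
\begin{gather*}
\widetilde R_z\psi=\frac1{z-i}\Big(\frac{F(i)}{F(z)}R_z\f-\psi\Big),\\
(\widetilde R_z\psi,\psi)=-\frac{|F(i)|^2}{(z^2+1)F(z)}+\frac{F(i)}{z^2+1}-\frac{\|\psi\|^2}{z-i}.
\end{gather*}
By the first formula, $P_{\f^\perp}\psi$ is cyclic for the part of $B$ complementary to $A_0$. By the second, its spectral measure is equivalent to $\nu_F$. Next, (N1) gives
\[
\log|yF(iy)|=C'+\int\Big(\frac t{t^2+y^2}-\frac t{1+t^2}\Big)(\eta_F-\one_{(0,\infty)})\,dt .
\]
The left side tends to zero as $y\to\infty$. For $y\ge1$ the integrand is nonnegative and increasing in $y$, so monotone convergence yields \eqref{logone}. Finally, the condition $-iyF(iy)\to1$ characterizes the Cauchy transforms of probability measures.

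The assertions about (I), (II$_1$) and (III$_1$) follow from (N2) and (N3).
\end{proof}

\subsection{The rank distance}
Let $d(A,B)$ be the least rank of a bounded selfadjoint operator $R$ with $A+R\cong B$. If there is no such operator of finite rank, put $d(A,B)=\infty$. The function $d$ is symmetric, it obeys the triangle inequality, and
\[
d(A_1\oplus A_2,B_1\oplus B_2)\le d(A_1,B_1)+d(A_2,B_2).
\]
These properties will be used without comment. By Proposition \ref{one},
\begin{equation}\label{done}
d(M_{\mu_F},M_{\nu_F})\le1\quad\text{if }F(z)=\exp\int\frac{\eta(t)\,dt}{t-z},\quad 0\le\eta\le1,\quad\eta\in L^1.
\end{equation}

\section{Infinite products and diagonal operators}
An \textit{oriented interval} is a compact interval $I$ of length $|I|>0$, one of whose endpoints is called initial, $p_I$, and the other terminal, $q_I$. Put $\chi_I=\one_I$ if $p_I<q_I$, and $\chi_I=-\one_I$ otherwise. Then
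\[
\exp\int\frac{\chi_I(t)\,dt}{t-z}=\frac{q_I-z}{p_I-z}.
\]
For a compact interval $I$, possibly a single point, and a finite set $X$, define
\[
\omega(I,X)=|I|\big(1+\dist(I,X)^{-1}\big)\quad\text{if }I\cap X=\emptyset ,
\]
and $\omega(I,X)=\infty$ otherwise. In particular, $\omega(I,\emptyset)=|I|$. This quantity is monotone in both arguments.

\begin{lemma}\label{product}
Let $\cI_1,\cI_2,\dots$ be finite families, each consisting of pairwise disjoint oriented intervals. Let $X_s$ be the set of endpoints of the intervals in $\cI_1\cup\dots\cup\cI_s$, with $X_0=\emptyset$. Assume that
\begin{enumerate}
\item each function $\eta_s=\sum_{r\le s}\sum_{I\in\cI_r}\chi_I$ takes a.e.\ only the values $0$ and $1$;
\item the numbers $\varepsilon_s=\sum_{I\in\cI_s}\omega(I,X_{s-1})$ satisfy $\sum_s\varepsilon_s<\infty$.
\end{enumerate}
If $P$ and $Q$ are the sets of all initial and all terminal points, then $d([P],[Q])\le1$.
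\end{lemma}
\begin{proof}
All the endpoints are distinct, and $\eta_s$ converges in $L^1$ to a function $\eta$. Let $F_s$ and $F$ correspond to $\eta_s$ and $\eta$ as in \eqref{done}, and write $\mu_s=\mu_{F_s}$, $\mu=\mu_F$. The function $F_s$ is rational, and $\mu_s$ consists of atoms at all the initial points in $X_s$. Since $F_s\to F$ pointwise, $\mu_s\to\mu$ vaguely. By \eqref{mass}, also $\mu_s(\dR)\to\mu(\dR)$.

The quotient $F_s/F_{s-1}$ lies between $e^{-\varepsilon_s}$ and $e^{\varepsilon_s}$ at each point of $X_{s-1}$. Comparing residues, we obtain for every initial point $p\in X_s$
\[
\mu(\{p\})\ge\limsup_{r\to\infty}\mu_r(\{p\})\ge\mu_s(\{p\})\exp\Big(-\sum_{r>s}\varepsilon_r\Big)>0 .
\]
Sum over these $p$ and let $s\to\infty$. This gives $\mu(P)\ge\mu(\dR)$. Hence $\mu$ is purely atomic and its set of atoms is exactly $P$. The same argument for $-1/F_s$ shows that $\nu_F$ is purely atomic with set of atoms $Q$. Now apply \eqref{done}.
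\end{proof}

\begin{lemma}\label{overlap}
Let $(I_k)$ be an at most countable family of oriented intervals with $\sum|I_k|<\infty$. Assume that each real number lies in at most $m$ of them, and that each endpoint has a neighborhood meeting only finitely many of them. Then the families $P=(p_{I_k})$ and $Q=(q_{I_k})$ satisfy $d([P],[Q])\le4m$.
\end{lemma}
\begin{proof}
Every finite subfamily splits into $m$ classes of pairwise disjoint intervals: assign the intervals to classes in the order of their left endpoints. By a diagonal argument the whole family splits in the same way. Divide each class in two according to orientation. By the symmetry of $d$, it remains to prove $d([P],[Q])\le2$ for disjoint intervals with $p_{I_k}<q_{I_k}$.

In this case the set $Y_j$ of endpoints of $I_1,\dots,I_j$ has positive distance from $\bigcup_{k>j}I_k$. Therefore $\sum_{k>j}\omega(I_k,Y_j)<\infty$. Choose $0=k_0<k_1<k_2<\dots$ such that
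\[
\sum_{k>k_{s+1}}\omega(I_k,Y_{k_s})\le2^{-s},
\]
and put $\cI_s=\{I_k:k_{s-1}<k\le k_s\}$. Lemma \ref{product} applies to $\cI_1,\cI_3,\dots$ and also to $\cI_2,\cI_4,\dots$.
\end{proof}

\section{Absorption of eigenvalues}\label{secpoint}
In this section $K\subseteq\dR$ is a nonempty closed set, and $\Lambda\subset\dR\setminus\partial K$ is a countable set having every point of $K$ as a limit point. An endpoint of a gap is called \textit{isolated} if it is an isolated point of $K$.

For each integer $j$, discard finitely many of the gaps contained in $[j,j+1]$ so that the remaining ones have total length at most $2^{-|j|}$. Call these remaining gaps \textit{small}, and all other gaps \textit{large}. The small gaps have finite total length, and a bounded interval meets only finitely many large gaps. Let $G_0$ be the union of the interior of $K$ and the small gaps.

\begin{lemma}\label{approach}
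If $x$ is a limit of points of $K$ from the left (from the right), then it is a limit from the same side of distinct points of $\Lambda\cap G_0$, no two of which lie in the same gap.
\end{lemma}
\begin{proof}
Take a strictly monotone sequence $x_j\in K$ tending to $x$ from the given side. Pick a point of $\Lambda$ strictly between $x_{3j-1}$ and $x_{3j+1}$ for each $j$. These points are separated by points of $K$. None of them lies in $\partial K$, and only finitely many lie in large gaps.
\end{proof}

\begin{lemma}\label{isolated}
Let $\Lambda'\subseteq\Lambda$ have every isolated point of $K$ as a limit point. Let $D$ be a family of points of $\dR\setminus K$ with at most two members in each gap. Assume that the gap containing $q\in D$ has an isolated endpoint $x(q)$, and that $\sum_{q\in D}|q-x(q)|<\infty$. Then
\[
d([\Lambda'],[\Lambda']\oplus[D])\le96 .
\]
\end{lemma}
\begin{proof}
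For an isolated point $x$ of $K$, let $N_x$ be the union of $\{x\}$ and the two adjacent gaps. For each $q\in D$ choose a strictly monotone sequence $\lambda_{q,1},\lambda_{q,2},\dots$ in $\Lambda'\cap N_{x(q)}$ that tends to $x(q)$, with $\lambda_{q,1}\ne q$. We may take these sequences pairwise disjoint and such that $\sum_q|\lambda_{q,1}-x(q)|<\infty$.

Put $\lambda_{q,0}=q$, and consider the oriented intervals from $\lambda_{q,k+1}$ to $\lambda_{q,k}$ for $k\ge0$. Their total length is finite. For fixed $q$ they lie in $N_{x(q)}$, cover no point more than three times, and accumulate only at $x(q)$. Each $x$ serves at most four members of $D$, and each real number lies in at most two sets $N_x$. So Lemma \ref{overlap} applies with $m=24$. The initial points form a subset $P$ of $\Lambda'$, and the terminal points are those of $P$ together with those of $D$.
\end{proof}

\begin{proposition}\label{point}
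Let $D\subset G_0$ be an at most countable set with at most one point in each gap. Then
\[
d([\Lambda],[\Lambda]\oplus[D])\le100 .
\]
\end{proposition}
\begin{proof}
Let $G_1$ be the union of the interior of $K$ and those small gaps that have no isolated endpoint. For $q\in G_1$, let $\Gamma(q)$ be the closure of the gap containing $q$, or $\{q\}$ if $q\in K$. These sets have the following properties.
\begin{enumerate}
\item[($\alpha$)] Any two of them coincide or are disjoint.
\item[($\beta$)] Lemma \ref{approach} applies from the left at the left end of $\Gamma(q)$, and from the right at its right end.
\item[($\gamma$)] A finite set $Z\subset\dR\setminus\partial K$ meets only finitely many of them, and $\sum\omega(\Gamma,Z)$ converges when taken over any countable collection of the others.
\end{enumerate}
For ($\gamma$), note that the closure of a gap which misses $Z$ has distance at least $\dist(\partial K,Z)>0$ from $Z$, and that the small gaps have finite total length.

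\textbf{Step 1.} \textit{The inductive scheme.}
The plan is to obtain each required eigenvalue by moving a point of $\Lambda$, and then to replace that point in the same way at the next stage.

At stage $s=1,2,\dots$ we construct finite sets $D_s\subseteq D\cap G_1$ and $P_s\subset\Lambda\cap G_0$, and two finite families $\cI'_s$, $\cI''_s$ of oriented intervals. The terminal points of $\cI'_s$ will form $D_s$. The terminal points of $\cI''_s$ will form $P_{s-1}\cap G_1$. The initial points of the two families together will form $P_s$. The initial points chosen in the whole construction will be distinct, and no two will lie in the same gap. Put
\[
Z_s=\bigcup_{r\le s}(D_r\cup P_r),\qquad P_0=Z_0=Z_{-1}=\emptyset .
\]
The sets $D_s$ will partition $D\cap G_1$, and we shall ensure that
\begin{align}
\sum_{q\in(D\cap G_1)\setminus(D_1\cup\dots\cup D_s)}\omega(\Gamma(q),Z_{s-1})&<2^{-s},\label{tailD}\\
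\sum_{p\in P_s\cap G_1}\omega(\Gamma(p),Z_{s-1})&<2^{-s}.\label{tailP}
\end{align}

\textbf{Step 2.} \textit{Stage $s$.}
By ($\gamma$) we can choose $D_s$, disjoint from $D_1,\dots,D_{s-1}$, so large that \eqref{tailD} holds. We also require that $D_1\cup\dots\cup D_s$ contain the first $s$ terms of a fixed enumeration of $D\cap G_1$, or all of them if there are fewer.

Let $Q$ be either $D_s$ or $P_{s-1}\cap G_1$, and write $\cI_r$ for $\cI'_r$ or $\cI''_r$ accordingly. The sets $\Gamma(q)$, $q\in Q$, are pairwise disjoint by ($\alpha$). If $s\ge2$, then \eqref{tailD} and \eqref{tailP} from the preceding stage give
\begin{equation}\label{small}
\sum_{q\in Q}\omega(\Gamma(q),Z_{s-2})<2^{1-s}.
\end{equation}
In particular, each $\Gamma(q)$ misses $Z_{s-2}$.

Let $\eta$ be the sum of the functions $\chi_I$ over $I\in\cI_{s-2}\cup\cI_{s-4}\cup\cdots$. By induction it takes a.e.\ only the values $0$ and $1$. Its jumps lie in $Z_{s-2}$, so it is constant near each $\Gamma(q)$, $q\in Q$. If this constant is $0$, choose a point $p\in\Lambda\cap G_0$ just to the left of $\Gamma(q)$. If it is $1$, choose $p$ just to the right of $\Gamma(q)$. Let $\cI_s$ consist of the intervals $I_q$ with initial point $p$ and terminal point $q$.

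By ($\beta$) the points $p$ can be taken arbitrarily close to $\Gamma(q)$. We take them so close that the intervals $I_q$ are pairwise disjoint, miss $Z_{s-2}$, and, for $s\ge2$, satisfy \eqref{small} with $I_q$ in place of $\Gamma(q)$. Then $\eta+\sum_q\chi_{I_q}$ again takes a.e.\ only the values $0$ and $1$.

Each $p$ is selected from an infinite sequence given by Lemma \ref{approach}. We can therefore avoid the finitely many initial points chosen earlier and the gaps containing them. By ($\gamma$) we can also make $\omega(\Gamma(p),Z_{s-1})$ as small as we like whenever $p\in G_1$. This secures \eqref{tailP} and completes stage $s$.

\textbf{Step 3.} \textit{Conclusion.}
Each of the four sequences
\[
(\cI'_1,\cI'_3,\dots),\quad(\cI'_2,\cI'_4,\dots),\quad(\cI''_1,\cI''_3,\dots),\quad(\cI''_2,\cI''_4,\dots)
\]
satisfies the hypotheses of Lemma \ref{product}. With $P=\bigcup_sP_s$ we obtain
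\[
d([P],[D\cap G_1]\oplus[P\cap G_1])\le4 .
\]
Put $\Lambda'=\Lambda\setminus(P\setminus G_1)$. Adding $[\Lambda\setminus P]$ to both operators gives
\begin{equation}\label{first}
d([\Lambda],[\Lambda']\oplus[D\cap G_1])\le4 .
\end{equation}
The sets $P\setminus G_1$ and $D\setminus G_1$ lie in small gaps with an isolated endpoint, and each of them has at most one point in each gap. In particular, every isolated point of $K$ is still a limit point of $\Lambda'$. Lemma \ref{isolated} now yields
\[
d([\Lambda'],[\Lambda]\oplus[D\setminus G_1])\le96 .
\]
Together with \eqref{first}, this proves the proposition.
\end{proof}

\section{Absorption of singular spectrum}
The first lemma produces the set $\Lambda$ needed in Section \ref{secpoint} from spectrum of any type.

\begin{lemma}\label{supply}
Let $\mu$ be a finite measure, let $K$ be the set of limit points of $\supp\mu$, and let $G\subseteq\dR$ be open and dense. There is $\f\in L^2(\mu)$ such that the eigenvalues of $M_\mu+(\cdot,\f)\f$ lying in $G$ have every point of $K$ as a limit point.
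\end{lemma}
\begin{proof}
Assume $K\ne\emptyset$. Let $T$ be a countable dense subset of $\supp\mu$, and let $O_1,O_2,\dots$ be the open intervals with rational endpoints that meet $K$. Each set $O_s\cap T$ is infinite. Every neighborhood of a point of $T$ contains a compact set of positive $\mu$-measure with at most one point in $T$. Indeed, take an atom if the neighborhood contains one, and otherwise use the regularity of $\mu$.

We construct such compact sets $E_s$, and positive multiples $\mu_s$ of $\mu\uphar E_s$ with $\mu_s(\dR)\le2^{-s}$. Put
\[
F_s(z)=1+\sum_{r\le s}\int\frac{d\mu_r(t)}{t-z}.
\]
At the same time we construct pairwise disjoint compact intervals $J_{1,s},\dots,J_{s,s}$ that miss $E_1\cup\dots\cup E_s$ and have these properties:
\begin{enumerate}
\item $J_{s,s}\subset O_s\cap G$, and $J_{k,s}\subseteq J_{k,s-1}$ for $k<s$;
\item $F_s$ has a zero in the interior of $J_{k,s}$, and $|F_s|\le2^{-s}$ on $J_{k,s}$;
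\item $\int(t-x)^{-2}d\mu_s(t)\le2^{-s}$ for $x\in J_{k,s}$ and $k<s$.
\end{enumerate}

At stage $s$, choose $t_0\in O_s\cap T$ outside the earlier sets $E_r$ and different from the zeros of $F_{s-1}$ in the intervals $J_{k,s-1}$. Shrink those intervals around their zeros so that they miss $t_0$. Near $t_0$ the function $F_{s-1}$ is identically $1$ or strictly increasing. Hence there are points $x\in G$, arbitrarily close to $t_0$, with
\[
w:=(x-t_0)F_{s-1}(x)>0 .
\]
Choose $E_s$ within distance $|x-t_0|/2$ of $t_0$, and normalize $\mu_s$ by the condition $F_s(x)=0$. Then $\mu_s$ is positive and $\mu_s(\dR)\le3w/2$.

Note that $w\to0$ as $x\to t_0$. So if $x$ is close enough to $t_0$, then $\mu_s(\dR)\le2^{-s}$, the bound in (3) holds on the shrunken intervals, and $F_s$ still changes sign on each of them. Take for $J_{k,s}$ sufficiently small intervals around the resulting zeros, and for $J_{s,s}$ a small interval around $x$.

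Define $\f$ by $|\f|^2\mu=\sum_s\mu_s$, and pick $x_k\in\bigcap_{s\ge k}J_{k,s}$. The points $x_k\in O_k\cap G$ are distinct. By (3), $\psi_k=\f/(t-x_k)$ belongs to $L^2(\mu)$. By (2), $1+(\psi_k,\f)=\lim_sF_s(x_k)=0$. Thus $\psi_k$ is an eigenvector of $M_\mu+(\cdot,\f)\f$ with eigenvalue $x_k$.
\end{proof}

We use the Simon--Wolff theorem \cite{SW} in the following form. \textit{If $\sigma$ is a finite measure and $\int(t-x)^{-2}d\sigma(t)<\infty$ for Lebesgue a.e.\ $x$, then $M_\sigma+\alpha(\cdot,1)1$ has pure point spectrum for a.e.\ $\alpha$.}

\begin{lemma}\label{diagonal}
Let $\sigma$ be a finite singular measure carried by a closed set $K$, and let $N\subset\dR$ be countable. There is an at most countable set $D$, disjoint from $N$, such that $d(M_\sigma,[D])\le1$ and the following holds. Each gap of $K$ contains at most one point $q$ of $D$, a gap that contains such a point has a finite left endpoint $x_q$, and
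\[
\sum_{q\in D\setminus K}(q-x_q)<\infty .
\]
\end{lemma}
\begin{proof}
Write $\sigma=\sum_j\sigma_j$, where the measures $\sigma_j$ are carried by disjoint compact sets of Lebesgue measure zero. The function $g_j(x)=\int(t-x)^{-2}d\sigma_j(t)$ is finite a.e.\ and tends to zero at infinity. Choose $w_j\in(0,1]$ so that the set $\{w_jg_j>2^{-j}\}$ has Lebesgue measure less than $2^{-j}$. By the Borel--Cantelli lemma, $\sum w_jg_j<\infty$ a.e. After replacing $\sigma$ by the equivalent measure $\sum w_j\sigma_j$, we may apply the Simon--Wolff theorem.

Let $F(z)=1+\alpha\int(t-z)^{-1}d\sigma(t)$. By (N2), a given point is an atom of $\nu_F$ for at most one $\alpha>0$. So we can fix $\alpha>0$ such that $\nu_F$ is purely atomic and its set of atoms $D$ misses $N$. Then $d(M_\sigma,[D])\le1$.

The function $F$ increases on each gap and is positive to the left of $K$. Hence a gap contains at most one point $q\in D$, and in that case $x_q$ is finite and $F<0$ on $(x_q,q)$. It follows from \eqref{mass} that $\sum(q-x_q)\le\int\eta_F\,dt<\infty$.
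\end{proof}

\begin{theorem}\label{absorb}
Let $A$ be a selfadjoint operator, and let $\sigma$ be a finite singular measure carried by $\sigma_e(A)$. Then
\[
d(A,A\oplus M_\sigma)\le c_0:=404 .
\]
\end{theorem}
\begin{proof}
Let $K$ be the set of limit points of the spectrum of $A$. The points of $\sigma_e(A)\setminus K$ are isolated eigenvalues of infinite multiplicity. Adding atoms there does not change $A$ up to unitary equivalence. So we may assume that $\sigma\ne0$ is carried by $K$.

The operator $A$ has a direct summand $M_\mu$ for which $\supp\mu$ is the whole spectrum of $A$. Apply Lemma \ref{supply} with $G=\dR\setminus\partial K$. This gives a set $\Lambda$ as in Section \ref{secpoint} and an operator $A_1$ with $d(A,A_1\oplus[\Lambda])\le1$.

Next apply Lemma \ref{diagonal}, where $N$ consists of $\Lambda$ and all endpoints of gaps of $K$. For the resulting set $D$ we have
\begin{equation}\label{reduce}
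d(A,A\oplus M_\sigma)\le3+d([\Lambda],[\Lambda]\oplus[D]).
\end{equation}
We split $D$ into four parts $D^{(j)}$ and estimate $d_j:=d([\Lambda],[\Lambda]\oplus[D^{(j)}])$.

(1) \textit{Points in small gaps.} Proposition \ref{point} gives $d_1\le100$.

(2) \textit{Points in large gaps whose left endpoint is isolated.} Lemma \ref{isolated} gives $d_2\le96$.

(3) \textit{Points in the other large gaps.} The intervals $[x_q,q]$, $q\in D^{(3)}$, are pairwise disjoint. They form a locally finite family of finite total length. By Lemma \ref{approach} we can choose points $p_q\in\Lambda\cap G_0$ to the left of $x_q$, no two in the same gap, so that the intervals $[p_q,q]$ still have these properties. By Lemma \ref{overlap}, the set $P=\{p_q\}$ satisfies $d([P],[D^{(3)}])\le4$. Proposition \ref{point}, applied to $P$, gives $d_3\le104$.

(4) \textit{Points in $K$.} Enumerate them as $q_1,q_2,\dots$. None is an endpoint of a gap, so Lemma \ref{approach} applies at each of them from both sides. We choose oriented intervals $I_s$ with terminal points $q_s$ and distinct initial points $p_s\in\Lambda\cap G_0$, no two in the same gap.

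Since $q_s\notin\Lambda$, the point $q_s$ is not in the set $X_{s-1}$ of earlier endpoints. Hence $\sum_{r<s}\chi_{I_r}$ is constant near $q_s$. Take $p_s<q_s$ if this constant is $0$, and $p_s>q_s$ if it is $1$. In either case choose $p_s$ so that $\omega(I_s,X_{s-1})\le2^{-s}$. By Lemma \ref{product}, the set $P=\{p_s\}$ satisfies $d([P],[D^{(4)}])\le1$. Proposition \ref{point} gives $d_4\le101$.

By \eqref{reduce}, $d(A,A\oplus M_\sigma)\le3+100+96+104+101=404$.
\end{proof}

\section{Perturbations of finite rank}
\begin{theorem}\label{rank}
For selfadjoint operators $A$ and $B$ the following are equivalent:
\begin{enumerate}
\item[\rm(i)] $B\cong A+R$ for some bounded selfadjoint operator $R$ of finite rank;
\item[\rm(ii)] for some $n$, conditions {\rm(I)}, {\rm(II$_n$)} and {\rm(III$_n$)} hold with a shift function $\xi\in L^1(\dR\setminus K)$.
\end{enumerate}
If $n$ is the least integer for which {\rm(ii)} holds, then
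\[
n\le d(A,B)\le(6c_0+2)n .
\]
\end{theorem}
\begin{proof}
An operator $R$ of rank $r$ is a sum of $r$ terms $\pm(\cdot,\f)\f$. Add these terms one at a time and apply Proposition \ref{one}. Summing the shift functions, we obtain (ii) with $n=r$.

Now assume (ii). For a selfadjoint operator $T$, let $T_K$ and $T_d$ be its spectral parts on $K$ and on $\dR\setminus K$. By the theory of spectral multiplicity,
\[
A\cong C\oplus A',\qquad B\cong C\oplus B',
\]
where $C$, $A'$ and $B'$ have the multiplicity functions $\min(m_A,m_B)$, $(m_A-m_B)_+$ and $(m_B-m_A)_+$. Here we set $\infty-\infty=0$. By (I) and (II$_n$), each of $A'_K$ and $B'_K$ is a direct sum of at most $n$ operators $M_\sigma$, with $\sigma$ singular and carried by $K$.

Extend $\xi$ by zero to $K$. Let $\eta_j^\pm$ be the indicator function of $\{\pm\xi\ge j\}$, so that
\begin{equation}\label{layers}
\xi=\sum_{j=1}^n\eta_j^+-\sum_{j=1}^n\eta_j^- .
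\end{equation}
Let $\mu_j^\pm$ and $\nu_j^\pm$ be the measures attached to $\eta_j^\pm$ by \eqref{done}. They are singular by (N2). Put
\[
X=\bigoplus_{j=1}^n\big(M_{\mu_j^+}\oplus M_{\nu_j^-}\big),\qquad
Y=\bigoplus_{j=1}^n\big(M_{\nu_j^+}\oplus M_{\mu_j^-}\big).
\]
Then $d(X,Y)\le2n$.

If $\xi$ rises by $k$ at a point outside $K$, then exactly $k$ of the $2n$ signed terms in \eqref{layers} rise there, and none falls. The corresponding statement holds when $\xi$ falls. Therefore (N3) gives $X_d\cong A'_d$ and $Y_d\cong B'_d$. With $Z=C\oplus A'_K\oplus B'_K$ it follows that
\begin{equation}\label{key}
A\oplus B'_K\oplus X_K\cong Z\oplus X,\qquad B\oplus A'_K\oplus Y_K\cong Z\oplus Y .
\end{equation}
Each of the operators $B'_K\oplus X_K$ and $A'_K\oplus Y_K$ is a direct sum of at most $3n$ operators $M_\sigma$, with $\sigma$ singular and carried by $K$. By Theorem \ref{absorb},
\[
d(A,Z\oplus X)\le3nc_0,\qquad d(B,Z\oplus Y)\le3nc_0 .
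\]
Hence $d(A,B)\le6nc_0+2n$.
\end{proof}

\section{Selfadjoint extensions of symmetric operators with finite deficiency indices}
\begin{theorem}\label{ext}
For selfadjoint operators $A$ and $B$ in infinite-dimensional spaces the following are equivalent:
\begin{enumerate}
\item[\rm(i)] $A$ and $B$ are unitarily equivalent to two selfadjoint extensions, without exit from the space, of a closed symmetric operator $S$ with finite deficiency indices $(r,r)$, where $S$ need not be densely defined;
\item[\rm(ii)] conditions {\rm(I)}, {\rm(II$_n$)} and {\rm(III$_n$)} hold for some $n$.
\end{enumerate}
The least possible values of $r$ and $n$ satisfy $n\le r\le(12c_0+4)n$.
\end{theorem}
\begin{proof}
Let $A$ and $B$ extend $S$. Their Cayley transforms $U_A$ and $U_B$ agree on a subspace of codimension $r$. So the resolvent difference has finite rank, and (I) follows from the Kato--Rosenblum theorem in its resolvent form \cite[Chapter X, \S4]{Ka}.

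The unitary operator $U_BU_A^*$ is the identity on the orthogonal complement of $\ran(U_B-U_A)$. Hence this range generates the same reducing subspace for $U_A$ as for $U_B$. On that subspace both operators have multiplicity at most $r$, and on its complement they coincide. This proves (II$_r$).

Let $J=(a-h,a+h)$. If $\rank E_A(J)>\rank E_B(J)+r$, then there is a nonzero $f\in\dom S\cap\ran E_A(J)$ with $E_B(J)f=0$, because $\dom S$ has codimension $r$ in $\dom A$. For this vector
\[
\|(A-a)f\|<h\|f\|\le\|(B-a)f\|,
\]
which contradicts $Af=Bf$. Thus
\begin{equation}\label{count}
\rank E_A(J)\le\rank E_B(J)+r,\qquad\rank E_B(J)\le\rank E_A(J)+r
\end{equation}
for every bounded open interval $J$. It follows that the essential spectra coincide, and that a shift function oscillates by at most $r$ on each gap. This proves (III$_r$).

Conversely, assume (ii). Whenever $B\cong A+R$ with $R$ of finite rank, the operator $S=A\uphar(\dom A\cap\ker R)$ satisfies (i) with $r=\rank R$. If $K=\dR$, Theorem \ref{rank} supplies such an $R$ at once.

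By (III$_n$), the operators $A$ and $B$ are both bounded or both unbounded. In the bounded case $K\ne\emptyset$. Subtract constants from $\xi$ on the two unbounded gaps to obtain a shift function that vanishes near infinity and is bounded by $2n$. Theorem \ref{rank} applies again.

It remains to treat unbounded operators with $K\ne\dR$. After a translation we may assume that $A^{-1}$ and $B^{-1}$ are bounded. They have the common essential spectrum $\{0\}\cup\{1/t:t\in K\}$, and they satisfy (I) and (II$_n$). The function $s\mapsto\xi(0)-\xi(1/s)$ is a shift function for them. It is bounded by $2n$ and vanishes near infinity. By Theorem \ref{rank}, $B^{-1}\cong A^{-1}+R$ with $\rank R\le(12c_0+4)n$. Both $A$ and $(A^{-1}+R)^{-1}$ extend the closed symmetric operator $S=A\uphar A^{-1}(\ker R)$, whose deficiency indices equal $\rank R$.
\end{proof}

\begin{remark}
Condition {\rm(III$_n$)} holds for some $n$ if and only if \eqref{count} holds for some $r$. Thus the classical restrictions on absolutely continuous spectrum, multiplicity and eigenvalue counts are the only restrictions on a pair of extensions.
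\end{remark}

\section{Compressions of finite codimension}
Write $A\sim B$ if some compression of $A$ of finite codimension is unitarily equivalent to some compression of $B$ of finite codimension. A compression of a compression is again a compression, and the intersection of two subspaces of finite codimension has finite codimension. Hence $\sim$ is an equivalence relation.

This relation is compatible with direct sums, and it is not affected by adding a finite-dimensional summand. Moreover, $d(A,B)<\infty$ implies $A\sim B$, because $A$ and $A+R$ have the same compression to $\ker R$.

\begin{lemma}\label{halfline}
Let $0\le\eta\le1$ vanish on $(0,\infty)$ or on $(-\infty,0)$, and assume that $\int\eta(t)(1+|t|)^{-1}dt<\infty$. Then $M_{\mu_F}\sim M_{\nu_F}$ for $F(z)=\exp\int\eta(t)(t-z)^{-1}dt$.
\end{lemma}
\begin{proof}
By reflection we may assume that $\eta$ vanishes on $(0,\infty)$. Then $G(z)=F(z)/(1-z)$ is a Nevanlinna function, with $\eta_G=\eta+\one_{(1,\infty)}$. The measure $\mu_G$ is equivalent to $\mu_F+\delta_1$, and $\nu_G$ is equivalent to $\nu_F$. Dominated convergence gives $F(iy)\to1$, so $-iyG(iy)\to1$. By Proposition \ref{one}, $M_{\nu_F}$ is unitarily equivalent to a compression of $M_{\mu_F}\oplus[\{1\}]$ of codimension one.
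\end{proof}

\begin{theorem}\label{comp}
For selfadjoint operators $A$ and $B$ the following are equivalent:
\begin{enumerate}
\item[\rm(i)] $A$ and $B$ have unitarily equivalent compressions of finite codimension;
\item[\rm(ii)] for some $n$, conditions {\rm(I)}, {\rm(II$_n$)} and {\rm(III$_n$)} hold with a shift function that satisfies \eqref{logint} for some integer $k$.
\end{enumerate}
\end{theorem}
\begin{proof}
A compression of codimension $r$ is the result of $r$ compressions of codimension one. So (i) implies (ii) by Proposition \ref{one} and \eqref{logone}, with $k$ equal to the difference of the two codimensions.

Assume (ii). Add the zero operator on $\dC^{|k|}$ to $B$ if $k>0$, and to $A$ if $k<0$. The new pair has the shift function $\xi-k\one_{(0,\infty)}$. After increasing $n$ we may therefore assume that $k=0$.

Repeat the construction in the proof of Theorem \ref{rank}, but replace each $\eta_j^\pm$ by its two restrictions to $(-\infty,0)$ and $(0,\infty)$. For the resulting operators, Lemma \ref{halfline} gives $X\sim Y$. The operators $X_d$ and $A'_d$ can now differ only in the finite multiplicity of the eigenvalue $0$, and the same is true of $Y_d$ and $B'_d$. Hence \eqref{key} holds with $\sim$ in place of $\cong$.

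The operators $B'_K\oplus X_K$ and $A'_K\oplus Y_K$ are still finite direct sums of operators $M_\sigma$, with $\sigma$ singular and carried by $K$. Each such $\sigma$ may be replaced by an equivalent finite measure. Theorem \ref{absorb} gives $A\sim Z\oplus X\sim Z\oplus Y\sim B$.
\end{proof}

\begin{corollary}
Let $A$ and $B$ be selfadjoint operators in infinite-dimensional spaces.
\begin{enumerate}
\item If they are bounded, then properties {\rm(a)}, {\rm(b)} and {\rm(c)} of the Introduction are equivalent.
\item Suppose that they have finite spectral multiplicity and the same spectrum, and that this spectrum has no isolated points. Then each of {\rm(a)}, {\rm(b)} and {\rm(c)} holds if and only if their absolutely continuous parts are unitarily equivalent.
\end{enumerate}
\end{corollary}
\begin{proof}
In case (1) a bounded shift function can be chosen to vanish near infinity. In case (2) one can take $\xi=0$.
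\end{proof}

\begin{remark}
For unbounded operators the three properties are different. Let $A=[(j)_{j\ge1}]$ and $B=[(j+a_j)_{j\ge1}]$, where $0\le a_j<1$. Up to a constant, the shift function is the indicator of $\bigcup_j(j,j+a_j)$. Property {\rm(a)} always holds. Property {\rm(b)} holds exactly when $\sum a_j/j<\infty$ or $\sum(1-a_j)/j<\infty$. Property {\rm(c)} holds exactly when $\sum a_j<\infty$.
\end{remark}

\begin{remark}
We have not tried to optimize $c_0$, and the theorems do not give the exact value of $d(A,B)$. This value can exceed $n$. For $A=[(2^{-j})_{j\ge1}]$ and $B=A\oplus[\{0\}]$ one has $n=1$. If $d(A,B)$ were $1$, then by {\rm(N2)} the two measures in Proposition \ref{one} would be the zero measure and a point mass. This contradicts \eqref{mass}.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Arl} Yu.M.~Arlinski\u{\i}, \textit{Compressions of selfadjoint and maximal dissipative extensions of non-densely defined symmetric operators}, arXiv:2409.10234.
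\bibitem{Ar} N.~Aronszajn, \textit{On a problem of Weyl in the theory of singular Sturm--Liouville equations}, Amer. J. Math. 79 (1957), 597--610.
\bibitem{AD} N.~Aronszajn and W.F.~Donoghue, \textit{On exponential representations of analytic functions in the upper half-plane with positive imaginary part}, J. Analyse Math. 5 (1956/57), 321--388.
\bibitem{CP} R.W.~Carey and J.D.~Pincus, \textit{Unitary equivalence modulo the trace class for self-adjoint operators}, Amer. J. Math. 98 (1976), 481--514.
\bibitem{CD} B.~\'Curgus and A.~Dijksma, \textit{Compressions of linear relations in Krein spaces}, arXiv:2611.07299.
\bibitem{DL} A.~Dijksma and H.~Langer, \textit{Compressions of self-adjoint extensions of a symmetric operator and M.G.~Krein's resolvent formula}, Integral Equations Operator Theory 90 (2018), Art.~41.
\bibitem{Do} W.F.~Donoghue, \textit{On the perturbation of spectra}, Comm. Pure Appl. Math. 18 (1965), 559--579.
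\bibitem{FP} K.~Fan and G.~Pall, \textit{Imbedding conditions for Hermitian and normal matrices}, Canad. J. Math. 9 (1957), 298--304.
\bibitem{Ka} T.~Kato, \textit{Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.
\bibitem{Mog} V.~Mogilevskii, \textit{On compressions of self-adjoint extensions of a symmetric linear relation}, arXiv:1812.00204.
\bibitem{Nud} M.A.~Nudelman, \textit{A generalization of Stenger's lemma to maximal dissipative operators}, Integral Equations Operator Theory 70 (2011), 301--305.
\bibitem{Po} A.~Poltoratski, \textit{Equivalence up to a rank one perturbation}, Pacific J. Math. 194 (2000), 175--188.
\bibitem{Si} B.~Simon, \textit{Trace Ideals and Their Applications}, 2nd ed., Amer. Math. Soc., 2005.
\bibitem{SW} B.~Simon and T.~Wolff, \textit{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Comm. Pure Appl. Math. 39 (1986), 75--90.
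\bibitem{St} W.~Stenger, \textit{On the projection of a selfadjoint operator}, Bull. Amer. Math. Soc. 74 (1968), 369--372.
\bibitem{Th} R.C.~Thompson, \textit{The behavior of eigenvalues and singular values under perturbations of restricted rank}, Linear Algebra Appl. 13 (1976), 69--78.
\end{thebibliography}
\end{document}
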